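\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumerate,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\SL{\mathscr L}
\newcommand\SA{\mathscr A}
\newcommand\SD{\mathscr D}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\dv{\operatorname{div}}
\newcommand\dvm{\operatorname{div}_m}
\newcommand\loc{\mathrm{loc}}
\numberwithin{equation}{section}

\begin{document}
\title[Derivative and time reversal inequalities]{Derivative and time reversal inequalities\\ for diffusions with integrable drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be an infinitesimally invariant probability measure for $\Delta+b$, where $b$ is only assumed to lie in $L^p(\mu)$ for some $1<p<\infty$. We prove that $\mu$ has a density $\rho$ whose logarithmic derivative lies in $L^p(\mu)$, with a bound independent of the dimension. More precisely, time reversal increases the $L^p$-norm of the drift by at most the factor $\max(p-1,1/(p-1))$, and this factor is optimal. The results extend to non-stationary solutions, to manifolds with non-negative Bakry--\'Emery curvature and to infinite dimensions.
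\end{abstract}

\keywords{Fokker--Planck--Kolmogorov equation, Invariant measure, Logarithmic derivative, Time reversal, Obstacle problem}
\subjclass[2020]{35Q84, 60J60, 58J65, 42B20}
\maketitle

\section*{Introduction}

Suppose that a probability measure $\mu$ on $\R^d$ solves the stationary Fokker--Planck--Kolmogorov equation
\[
\Delta\mu-\dv(b\mu)=0 .
\]
Bogachev and R\"ockner \cite{BR} proved that if $|b|\in L^2(\mu)$, then $\mu$ has a weakly differentiable density $\rho$ and
\[
\int\Big|\frac{\nabla\rho}{\rho}\Big|^2d\mu\le\int|b|^2\,d\mu .
\]
This estimate asks for no regularity of $b$ and does not involve the dimension, which makes it a basic tool in the study of invariant measures; see \cite{BKRS}, and \cite{BRW} for manifolds. Its non-stationary counterpart is F\"ollmer's theorem \cite{Follmer} that a drift of finite energy still has finite energy after time reversal. The proof is Hilbertian: $\nabla\rho/\rho$ is the orthogonal projection of $b$ onto the closure of the gradients in $L^2(\mu)$.

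It is therefore a natural question whether $|b|\in L^p(\mu)$ implies $|\nabla\rho|/\rho\in L^p(\mu)$ for other exponents. For $p=1$ the question stood for a long time, until Bogachev, Popova and Shaposhnikov \cite{BPS} answered it in the negative. For the remaining exponents, the results known to us either bound $\rho$ and $\nabla\rho$ in unweighted spaces, or obtain the integrability of $\nabla\rho/\rho$ from pointwise conditions on $b$; see \cite{MPR} and \cite[Chapter~3]{BKRS}. As far as we know, the question has remained open for $1<p<\infty$, $p\neq2$, even if the constant may depend on $d$. Weighted Calder\'on--Zygmund theory does not apply, because the weight $\rho^{1-p}$ depends on the solution and need not be a Muckenhoupt weight.

We answer the question for all $1<p<\infty$. The quantity to estimate turns out to be the drift of the time-reversed diffusion,
\[
\hat b:=2\,\frac{\nabla\rho}{\rho}-b .
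\]
With $p^*:=\max(p,p/(p-1))$, Theorem \ref{thm:main} states that
\[
\|\hat b\|_{L^p(\mu)}\le(p^*-1)\,\|b\|_{L^p(\mu)},\qquad\text{and hence}\qquad
\Big\|\frac{\nabla\rho}{\rho}\Big\|_{L^p(\mu)}\le\frac{p^*}{2}\,\|b\|_{L^p(\mu)} .
\]
The constant $p^*-1$ is optimal in every dimension $d\ge2$. The same inequalities hold for perturbations $\Delta+Z+b$ of a symmetric operator $\Delta+Z$ with $\Ric_Z\ge0$, under a mild cut-off condition. They also hold in space-time for solutions started from the equilibrium of $\Delta+Z$ (Theorem \ref{thm:evol}).

One of our tools appears in the work of Thalmaier and Thompson \cite{TT} on derivatives in the forward variable. They treat such a derivative as a divergence. They then use the fact that the divergence intertwines the scalar semigroup with a semigroup on vector fields, which a martingale argument expresses through damped parallel transport; see also \cite{DT,EL}. In their formulae the derivative of the drift enters the damping. We apply the intertwining to the reference operator alone and feed the flux $\rho b$ into it as a source term, so that $b$ is never differentiated. The intertwining then says that if the flux is altered by applying the heat operator to a vector field $w$, the density is altered by the divergence of $w$. In particular, neither changes where $w$ vanishes.

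In Section \ref{sec:one} we use this to truncate the drift of a smooth solution. Given $\lambda>0$, we find a second solution, with drift bounded by $\lambda$, which coincides with the first outside a set $E$ satisfying
\[
\lambda\,\mu(E)\le\int_E|b|\,d\mu .
\]
The field $w$ solves an obstacle problem. The idea of replacing the Calder\'on--Zygmund decomposition by an obstacle problem, in order to obtain dimension-free bounds, is taken from the work of Ouyang, Spector and Stockdale \cite{OSS} on the Riesz transform. Our problem is vector-valued and parabolic, and its constraint depends on the unknown through $\dv w$. This dependence keeps the new density positive and makes the $L^2$ theory available for it. The passage from $L^2$ to $L^p$ uses the special functions of Burkholder \cite{Burk}, through the integral representations in \cite{BMS,Os}.

In Section \ref{sec:two} we remove the smoothness assumption, prove the two theorems and derive shift inequalities and an infinite-dimensional version. We also linearize at a constant density, which gives, in the plane,
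\[
\|\partial f\|_p\le(p^*-1)\|\bar\partial f\|_p .
\]
This is the inequality conjectured by Iwaniec \cite{Iw}; compare the bound $1.575\,(p^*-1)$ of \cite{BJ}. In this linear case our argument reduces to a short combination of the ideas in \cite{OSS} and \cite{Burk}, which may have been noticed elsewhere, and we claim no priority for it. The subject of this paper is the nonlinear inequality.

\section{Regular Solutions}\label{sec:one}

\subsection{Preliminaries}

Let $M$ be a complete connected Riemannian manifold and $V\in C^\infty(M)$. Put
\[
m=e^V\mathrm{vol},\qquad Z=\nabla V,\qquad \SL=\Delta+Z,\qquad \dvm W=\dv W+\langle Z,W\rangle .
\]
The norms $\|\cdot\|_q$ on $M$ refer to $m$, and integrals over subsets of $\R\times M$ refer to $ds\,dm$ unless another measure is shown. Two hypotheses are in force throughout.
\begin{enumerate}[(H1)]
\item $\Ric_Z:=\Ric-\nabla Z\ge0$.
\item There are $\chi_k\in C_c^\infty(M)$ with $0\le\chi_k\le1$, $\chi_k\to1$ pointwise, $|\nabla\chi_k|\le1/k$ and $\SL\chi_k\ge-1/k$.
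\end{enumerate}
Condition (H2) holds whenever there is a smooth proper function $r\ge1$ with $|\nabla r|\le Cr$ and $\SL r\le Cr$. One takes $\psi(R^{-1}\log r)$, with $\psi$ a non-increasing cut-off function and $R$ large. Both hypotheses are therefore satisfied in the following cases:
\begin{itemize}
\item $M=\R^d$ and $V$ is concave, with $r=(1+|x|^2)^{1/2}$; this includes Lebesgue and Gaussian measure;
\item $M$ is compact and $\Ric_Z\ge0$;
\item $V=0$ and $\Ric\ge0$, with $r$ the smooth distance-like function of \cite[Chapter~I]{SY}.
\end{itemize}

\begin{definition}
A \emph{solution} on $[0,S]$ consists of a weakly continuous family $(\mu_s)$ of probability measures on $M$ and a Borel time-dependent vector field $b$, integrable with respect to $\bar\mu(ds,dx):=\mu_s(dx)\,ds$, such that
\begin{equation}\label{eq:weak}
\mu_t(f)-\mu_0(f)=\int_0^t\!\!\int\big(\SL f+\langle b_s,\nabla f\rangle\big)\,d\mu_s\,ds
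\end{equation}
for all $t\in[0,S]$ and $f\in C_c^\infty(M)$. It is \emph{regular} if $\mu_s=\rho_sm$, where $\rho>0$ and $b$ are smooth on $[0,S]\times M$.
\end{definition}

For a regular solution we call $F:=\rho b$ the \emph{flux} and
\[
\hat b:=2\nabla\log\rho-b
\]
the \emph{reversed drift}. Equation \eqref{eq:weak} can be written in either of the forms
\[
\partial_s\rho=\SL\rho-\dvm(\rho b),\qquad -\partial_s\rho=\SL\rho-\dvm(\rho\hat b).
\]
So if $|\hat b|\in L^1(\bar\mu)$, then $(\mu_{S-s},\hat b_{S-s})$ is a regular solution whose reversed drift is $b_{S-s}$. We refer to it as the \emph{reversed solution}.

\subsection{Commutation formulae}

Let $P_t$ be the semigroup generated by $\SL$, and let $P_t^{(1)}$ be the semigroup on vector fields generated by $\SL^{(1)}:=\square+\nabla_Z-\Ric_Z$, where $\square$ is the connection Laplacian. Both are symmetric with respect to $m$. We recall the following consequences of (H1), for which see \cite{Bakry,EL} and \cite[Section~1]{TT}. The $\SL$-diffusion $X$ does not explode, so $P_t1=1$. Moreover
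\[
P_t^{(1)}W(x)=\E\big[Q_t\,/\!/_t^{-1}W(X_t(x))\big],
\]
where $/\!/_t$ is parallel transport and the damping $Q_t$ has norm at most $1$. For $f\in C_c^\infty(M)$ and for bounded measurable $g$ we have
\begin{equation}\label{eq:facts}
|P^{(1)}_tW|\le P_t|W|,\qquad \nabla P_tf=P_t^{(1)}\nabla f,\qquad \|\nabla P_tg\|_\infty\le(2t)^{-1/2}\|g\|_\infty ,
\end{equation}
the last bound being a consequence of Bismut's formula. In particular $P_t$ and $P_t^{(1)}$ are strongly continuous contraction semigroups on $L^1$. For $t>0$ define
\[
K_tW:=\dvm P_t^{(1)}W .
\]

\begin{lemma}\label{lem:K}
For every integrable vector field $W$ and every bounded measurable $f$,
\begin{equation}\label{eq:dual}
\int f\,K_tW\,dm=-\int\langle\nabla P_tf,W\rangle\,dm .
\end{equation}
Furthermore $\int K_tW\,dm=0$, and $\|K_tW\|_q\le(2t)^{-1/2}\|W\|_q$ for $q=1,2$.
\end{lemma}

\begin{proof}
For $f\in C_c^\infty(M)$, formula \eqref{eq:dual} follows from \eqref{eq:facts} and the symmetry of $P^{(1)}_t$. By duality, the $L^1$ bound then follows from the last estimate in \eqref{eq:facts}, and the $L^2$ bound from the spectral theorem. If $f_j\to f$ boundedly and almost everywhere, then $\nabla P_tf_j\to\nabla P_tf$ boundedly and pointwise. This extends \eqref{eq:dual} to bounded $f$, and we may take $f=1$.
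\end{proof}

Let $\SD$ be the set of smooth functions $f$ for which $f$, $\nabla f$ and $\SL f$ are bounded. It contains $P_tC_c^\infty(M)$.

\begin{lemma}\label{lem:mild}
Every solution satisfies \eqref{eq:weak} for all $f\in\SD$. For a regular solution and almost every $t$,
\begin{equation}\label{eq:mild}
\rho_t=P_t\rho_0-\int_0^tK_{t-s}F_s\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Inserting $\chi_k$ in \eqref{eq:weak} shows that $\int\SL\chi_k\,d\bar\mu\to0$. Since $|\SL\chi_k|\le\SL\chi_k+2/k$, also $\int|\SL\chi_k|\,d\bar\mu\to0$. The first claim follows on inserting $\chi_kf$ and letting $k\to\infty$.

Now let $f\in C_c^\infty(M)$ and $g_s=P_{t-s}f$. The maps $s\mapsto g_s$, $\nabla g_s$, $\SL g_s$ are Lipschitz for the supremum norm, and $\partial_sg=-\SL g$. Apply \eqref{eq:weak} on the intervals of a partition of $[0,t]$, with $g$ frozen on each, and let the mesh tend to zero. This gives
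\[
\mu_t(f)=\mu_0(P_tf)+\int_0^t\!\!\int\langle b_s,\nabla P_{t-s}f\rangle\,d\mu_s\,ds .
\]
For almost every $t$ we have $\int_0^t(t-s)^{-1/2}\|F_s\|_1ds<\infty$, and then \eqref{eq:mild} follows from Lemma \ref{lem:K}.
\end{proof}

The next lemma is an integrated form of Kato's inequality.

\begin{lemma}\label{lem:kato}
Let $H$ be an integrable time-dependent vector field on $[0,S]\times M$, and put $w_t=\int_0^tP^{(1)}_{t-s}H_s\,ds$. Then
\[
\int_{\{w\ne0\}}\Big\langle\frac{w}{|w|},H\Big\rangle+\int_{\{w=0\}}|H|\ \ge0 .
\]
\end{lemma}

\begin{proof}
Put $N(t)=\|w_t\|_1$. As $P^{(1)}_t$ is a contraction, $N(t)-\int_0^t\|H_s\|_1ds$ is non-increasing. Hence $N$ is differentiable almost everywhere, and $0\le N(S)\le\int_0^SN'(t)\,dt$. At a Lebesgue point $t$ of $s\mapsto H_s\in L^1$ we have
\[
w_{t+h}=P_h^{(1)}(w_t+hH_t)+o(h)\quad\text{in }L^1\text{ as }h\downarrow0 .
\]
For almost every $t$ it follows that
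\[
N'(t)\le\lim_{h\downarrow0}\frac{\|w_t+hH_t\|_1-\|w_t\|_1}{h}
=\int_{\{w_t\ne0\}}\Big\langle\frac{w_t}{|w_t|},H_t\Big\rangle dm+\int_{\{w_t=0\}}|H_t|\,dm .\qedhere
\]
\end{proof}

\subsection{Bounded drifts}

Fix $S,\lambda>0$ and a probability density $\rho_0$. Let $\SA_\lambda$ be the set of measurable vector fields $a$ on $[0,S]\times M$ with $|a|\le\lambda$. In the weak$^*$ topology of $L^\infty$ it is convex, compact and metrizable.

Since we do not assume finite entropy, we work with a truncation of $r\log r$. For $\theta\in C_c^\infty((0,\infty))$ with $0\le\theta\le1$, define
\begin{equation}\label{eq:phi}
\varphi(r)=\int_0^r(r-t)\frac{\theta(t)}{t}\,dt,\qquad \zeta(r)=\int_0^r\sqrt{\frac{\theta(t)}{t}}\,dt .
\end{equation}
Both functions are Lipschitz and vanish near $0$, and $\varphi$ is convex and non-negative.

\begin{lemma}\label{lem:bounded}
For each $a\in\SA_\lambda$ the equation
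\begin{equation}\label{eq:sigma}
\sigma_t=P_t\rho_0-\int_0^tK_{t-s}(a_s\sigma_s)\,ds
\end{equation}
has a unique solution $\sigma=\sigma[a]$ in $L^1([0,S]\times M)$. It belongs to $C([0,S];L^1)$, each $\sigma_t$ is a probability density, and the following hold.
\begin{enumerate}[\rm(i)]
\item On every compact subset of $(0,S)\times M$, the function $\sigma$ is bounded and H\"older continuous, uniformly in $a$.
\item $\nabla\zeta(\sigma)$ is square integrable, and
\[
\int\big|2\nabla\zeta(\sigma)-a\sqrt{\theta(\sigma)\sigma}\big|^2\le\int\theta(\sigma)\sigma|a|^2+4\int\big(\varphi(\rho_0)-\varphi(\sigma_S)\big)\,dm .
\]
\item If $a_j\to a$ in $\SA_\lambda$, then $\sigma[a_j]\to\sigma[a]$ in $L^1([0,S]\times M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give time the weight $e^{-\kappa t}$, with $\kappa$ large. By Lemma \ref{lem:K}, the integral operator in \eqref{eq:sigma} is then a strict contraction on $L^1([0,S];L^1)$, on $C([0,S];L^1)$ and on $C([0,S];L^2)$. This gives existence, uniqueness and continuous dependence on the initial value. The same lemma gives conservation of mass.

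Let $\sigma^k$ be the solution with initial value $\rho_0\wedge k\in L^1\cap L^2$, so that $\sigma^k\to\sigma$ in $C([0,S];L^1)$. By uniqueness in $C([0,S];L^2)$, it is the variational solution of
\[
\partial_s\sigma^k=\SL\sigma^k-\dvm(a\sigma^k)
\]
in $L^2([0,S];H^1)\cap H^1([0,S];H^{-1})$. Testing with its negative part and applying Gronwall's lemma gives $\sigma^k\ge0$. The $\sigma^k$ are thus non-negative weak solutions, of mass at most $1$, of a parabolic equation whose coefficients are locally bounded uniformly in $a$. The parabolic Harnack inequality and the H\"older estimate of \cite{AS} give (i).

Testing with $\varphi'(\sigma^k)$ yields
\[
\int\big(\varphi(\sigma^k_S)-\varphi(\sigma^k_0)\big)\,dm=\int\frac{\theta(\sigma^k)}{\sigma^k}\,\big\langle\nabla\sigma^k,a\sigma^k-\nabla\sigma^k\big\rangle ,
\]
which is (ii) for $\sigma^k$, with equality. As $k\to\infty$ the right-hand side of (ii) converges, because $\varphi$ and $r\mapsto\theta(r)r$ are Lipschitz. The vector fields on the left are then bounded in $L^2$ and converge as distributions. So (ii) follows by weak lower semicontinuity.

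Finally, testing with the functions in (H2) gives
\[
\int(1-\chi_k)\,\sigma_t\,dm\le\int(1-\chi_k)\,\rho_0\,dm+\frac{(1+\lambda)S}{k}.
\]
Together with (i), this shows that $\{\sigma[a]:a\in\SA_\lambda\}$ is relatively compact in $L^1([0,S]\times M)$. If $a_j\to a$ and $\sigma[a_j]\to\sigma'$ along a subsequence, then $a_j\sigma[a_j]\to a\sigma'$ weakly in $L^1$. Hence $\sigma'$ solves \eqref{eq:sigma}, and (iii) follows from uniqueness.
\end{proof}

\subsection{A truncation of the drift}

The following proposition is the main step of the paper.

\begin{prop}\label{prop:trunc}
Consider a regular solution on $[0,S]$, with density $\rho$ and drift $b$, and let $\lambda>0$. There exist $a\in\SA_\lambda$ and an open set $E\subset(0,S)\times M$ such that $\sigma=\sigma[a]$, started from $\rho_0$, satisfies
\begin{enumerate}[\rm(i)]
\item $\sigma=\rho$ and $a=b$ almost everywhere outside $E$;
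\item $\int_E\sigma=\bar\mu(E)$;
\item $\lambda\,\bar\mu(E)\le\int_E|b|\,d\bar\mu$.
\end{enumerate}
\end{prop}

\begin{proof}
For $a\in\SA_\lambda$ and $\sigma=\sigma[a]$ define the vector field $w=w[a]$ by
\[
w_t=\int_0^tP^{(1)}_{t-s}(F_s-a_s\sigma_s)\,ds .
\]
Subtracting \eqref{eq:mild} from \eqref{eq:sigma}, we see that in the sense of distributions
\begin{equation}\label{eq:w}
\dvm w=\sigma-\rho,\qquad(\partial_s-\SL^{(1)})w=F-a\sigma .
\end{equation}
We have $\|w_t\|_1\le\int|F|+\lambda S$. By Lemma \ref{lem:bounded}\,(i), the field $F-a\sigma$ is locally bounded in $(0,S)\times M$, uniformly in $a$. The operator $\SL^{(1)}$ has smooth coefficients and scalar principal part, so the interior $L^q$ estimates for parabolic equations \cite{LSU} apply. They show that $w$, $\nabla w$, $\nabla^2w$ and $\partial_sw$ are bounded in $L^q_\loc((0,S)\times M)$ for each $q<\infty$, uniformly in $a$. In particular the fields $w[a]$ are locally bounded and equicontinuous.

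If $a_j\to a$ in $\SA_\lambda$, then $a_j\sigma[a_j]\to a\sigma[a]$ weakly in $L^1$ by Lemma \ref{lem:bounded}\,(iii). Thus $w[a_j]\to w[a]$ weakly in $L^1$, and hence locally uniformly in $(0,S)\times M$.

Now put
\[
\Gamma(a):=\Big\{a'\in\SA_\lambda:\ a'=\lambda\frac{w[a]}{|w[a]|}\ \text{ a.e. on }\{w[a]\ne0\}\Big\}.
\]
This set is non-empty and convex. The graph of $\Gamma$ is closed: if $a_j\to a$ and $a_j'\in\Gamma(a_j)$, then $a_j'\to\lambda w[a]/|w[a]|$ boundedly and almost everywhere on $\{w[a]\ne0\}$. The Kakutani--Fan--Glicksberg theorem \cite{Gl} states that a correspondence with closed graph and non-empty convex values, from a compact convex subset of a Hausdorff locally convex space to itself, has a fixed point. So there is an $a\in\Gamma(a)$. Fix such an $a$, and let
\[
E:=\{(s,x)\in(0,S)\times M:\ w_s(x)\ne0\}.
\]

The derivatives of a Sobolev function vanish almost everywhere on its zero set. Applying this to $w$, and then to $\nabla w_s$ for almost every $s$, we find that $\partial_sw$, $\nabla w$ and $\nabla^2w$ vanish almost everywhere outside $E$. By \eqref{eq:w}, we have $\sigma=\rho$ and $a\sigma=F$ there. Since $\rho>0$, this proves (i). Both $\sigma$ and $\rho$ have total integral $S$, so (ii) follows from (i).

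Lastly, apply Lemma \ref{lem:kato} to $H=F-a\sigma$, which vanishes almost everywhere outside $E$. On $E$ we have $\langle w/|w|,a\rangle=\lambda$, and therefore
\[
0\le\int_E\Big\langle\frac w{|w|},F\Big\rangle-\lambda\int_E\sigma\le\int_E|b|\,d\bar\mu-\lambda\,\bar\mu(E).\qedhere
\]
\end{proof}

\subsection{An inequality for the reversed drift}

For $x,y\ge0$ and $\lambda>0$, Burkholder's elementary functions are
\begin{align*}
u_\lambda(x,y)&:=\begin{cases}y^2-x^2,&x+y\le\lambda,\\ \lambda^2-2\lambda x,&x+y>\lambda,\end{cases}\\
\tilde u_\lambda(x,y)&:=u_\lambda(y,x)+y^2-x^2=\big((y-\lambda)^2-x^2\big)\,1_{\{x+y>\lambda\}} .
\end{align*}
From the identity $\lambda^2-2\lambda x=(\lambda-x)^2-x^2$ one reads off that
\begin{align}
u_\lambda(x,y)&\le\lambda^2-2\lambda x,\label{eq:u1}\\
u_\lambda(x,y)&\le y^2-x^2\qquad\text{if }x\le\lambda,\label{eq:u2}\\
-\min(x^2,2\lambda x)\le u_\lambda(x,y)&\le\min(\lambda,y)^2.\label{eq:u3}
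\end{align}

With $\theta$ and $\varphi$ as in \eqref{eq:phi}, let $\varphi_*$ be the infimum of $\int\varphi(f)\,dm$ over all probability densities $f$. Then $\varphi_*\ge0$. If $m(M)=1$, then $\varphi_*=\varphi(1)$ by Jensen's inequality.

\begin{prop}\label{prop:key}
Every regular solution on $[0,S]$ satisfies, for all $\lambda>0$,
\[
\int u_\lambda(|b|,|\hat b|)\,d\bar\mu\le4\Big(\int\varphi(\rho_0)\,dm-\varphi_*\Big)+\int\big(1-\theta(\rho)\big)\min(\lambda,|\hat b|)^2\,d\bar\mu .
\]
\end{prop}

\begin{proof}
The left-hand side is finite by \eqref{eq:u3}. Take $a$, $\sigma$ and $E$ from Proposition \ref{prop:trunc}, and write $D=\int\varphi(\rho_0)\,dm-\varphi_*$. Almost everywhere outside $E$ we have $a=b$ and $\zeta(\sigma)=\zeta(\rho)$, hence also $\nabla\zeta(\sigma)=\nabla\zeta(\rho)$. Consequently
\[
2\nabla\zeta(\sigma)-a\sqrt{\theta(\sigma)\sigma}=\sqrt{\theta(\rho)\rho}\;\hat b\qquad\text{a.e. on }E^c .
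\]
In Lemma \ref{lem:bounded}\,(ii), discard the contribution of $E$ on the left. On the right, bound it by $\lambda^2\int_E\sigma=\lambda^2\bar\mu(E)$. This gives
\begin{equation}\label{eq:good}
\int_{E^c}\theta(\rho)\big(|\hat b|^2-|b|^2\big)\,d\bar\mu\le\lambda^2\bar\mu(E)+4D .
\end{equation}
On $E^c$ we have $|b|=|a|\le\lambda$ almost everywhere, so by \eqref{eq:u2} and \eqref{eq:u3}
\[
u_\lambda(|b|,|\hat b|)\le\theta(\rho)\big(|\hat b|^2-|b|^2\big)+\big(1-\theta(\rho)\big)\min(\lambda,|\hat b|)^2\qquad\text{on }E^c.
\]
On $E$ we use \eqref{eq:u1} and Proposition \ref{prop:trunc}\,(iii):
\[
\int_Eu_\lambda(|b|,|\hat b|)\,d\bar\mu\le\lambda^2\bar\mu(E)-2\lambda\int_E|b|\,d\bar\mu\le-\lambda^2\bar\mu(E).
\]
When the two parts are added, this cancels the term $\lambda^2\bar\mu(E)$ in \eqref{eq:good}.
\end{proof}

To pass to $L^p$ we integrate over $\lambda$, as in \cite{BMS,Os}. The proof is included because we cannot assume in advance that $|\hat b|\in L^p$.

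\begin{lemma}\label{lem:burk}
Let $x,y\ge0$ be finite measurable functions on a finite measure space, with $x\in L^p$. Then $\|y\|_{L^p}\le(p^*-1)\|x\|_{L^p}$ in each of the following cases:
\begin{enumerate}[\rm(i)]
\item $1<p\le2$ and $\int u_\lambda(x,y)\le0$ for all $\lambda>0$;
\item $2<p<\infty$, $y\in L^2$ and $\int\tilde u_\lambda(x,y)\le0$ for all $\lambda>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p=2$, let $\lambda\to\infty$ and use Fatou's lemma with the lower bound $u_\lambda\ge-x^2$. For $p\ne2$, put $U_p:=(y-(p^*-1)x)(x+y)^{p-1}$. Burkholder's pointwise inequality \cite{Burk} reads
\[
y^p-(p^*-1)^px^p\le p\,(1-1/p^*)^{p-1}\,U_p ,
\]
so it suffices to prove $\int U_p\le0$. Direct integration gives
\begin{align*}
\int_0^\infty\lambda^{p-3}u_\lambda\,d\lambda&=\frac{2}{p(2-p)}\,U_p&&(1<p<2),\\
\int_0^\infty\lambda^{p-3}\tilde u_\lambda\,d\lambda&=\frac{2}{p(p-1)(p-2)}\,U_p&&(p>2).
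\end{align*}

In case (i), the integral $\int_0^\infty\lambda^{p-3}\min(x^2,2\lambda x)\,d\lambda$ is a constant multiple of $x^p$. By \eqref{eq:u3} we may therefore exchange the order of integration, and the claim follows.

In case (ii), put $I_\Lambda:=\int_0^\Lambda\lambda^{p-3}\tilde u_\lambda\,d\lambda$. Since $|\tilde u_\lambda|\le(x+y)^2$, Fubini's theorem gives $\int I_\Lambda\le0$. The claim follows from Fatou's lemma once we know that $I_\Lambda\ge-C_px^p$. This is clear where $y\le2^{p-1}x$. Where $y>2^{p-1}x$, we have
\[
\tilde u_\lambda\ge\tfrac14y^2\,1_{\{\lambda\le y/2\}}-x^2\,1_{\{\lambda<2y\}} .
\]
For $\Lambda\le y/2$ the integrand is then non-negative. For $\Lambda>y/2$ we obtain
\[
(p-2)I_\Lambda\ge2^{-p}y^p-2^{p-2}x^2y^{p-2}\ge0 .\qedhere
\]
\end{proof}

\section{Measure Solutions}\label{sec:two}

\subsection{Smoothing}

For a finite measure $\nu$ and a $\nu$-integrable vector field $W$, we define the function $P_t\nu$ and the vector field $P_t^{(1)}(W\nu)$ by duality with respect to $m$. They solve the respective heat equations and are bounded in $L^1$. By interior regularity they are smooth, with local bounds on all derivatives that depend only on the total variation of $\nu$, respectively $W\nu$. By \eqref{eq:facts},
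\begin{equation}\label{eq:dom}
|P_t^{(1)}(W\nu)|\le P_t(|W|\nu).
\end{equation}

Let $(\mu_s,b_s)_{s\in\R}$ be a solution on every compact interval. Choose a smooth probability density $\eta_\varepsilon$ supported in $(0,\varepsilon)$, and set
\[
\rho_s^\varepsilon=\int\eta_\varepsilon(r)\,P_\varepsilon\mu_{s-r}\,dr,\qquad
F_s^\varepsilon=\int\eta_\varepsilon(r)\,P^{(1)}_\varepsilon(b_{s-r}\mu_{s-r})\,dr .
\]
Write $\mu^\varepsilon_s=\rho^\varepsilon_sm$ and $b^\varepsilon=F^\varepsilon/\rho^\varepsilon$.

\begin{lemma}\label{lem:smooth}
The pair $(\mu^\varepsilon,b^\varepsilon)$ is a regular solution on every compact interval, and for $p\ge1$
\begin{equation}\label{eq:cost}
\int|b_s^\varepsilon|^p\,d\mu_s^\varepsilon\le\int\eta_\varepsilon(r)\int|b_{s-r}|^p\,d\mu_{s-r}\,dr .
\end{equation}
Suppose moreover that $1<p<\infty$ and that $\|\hat b^\varepsilon\|_{L^p(\bar\mu^\varepsilon)}\le C$ on $[0,S]\times M$ for all $\varepsilon>0$. Then for almost every $s\in[0,S]$ we have $\mu_s=\rho_sm$ with $\rho_s\in W^{1,1}_\loc(M)$. The field $\hat b:=2\nabla\rho/\rho-b$ satisfies $\|\hat b\|_{L^p(\bar\mu)}\le C$ on $[0,S]\times M$.
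\end{lemma}

\begin{proof}
Both $\rho^\varepsilon$ and $F^\varepsilon$ are smooth, and $\rho^\varepsilon>0$. For $f\in C_c^\infty(M)$, Lemma \ref{lem:mild} allows us to insert $P_\varepsilon f$ in \eqref{eq:weak}. Since $\SL P_\varepsilon f=P_\varepsilon\SL f$ and $\nabla P_\varepsilon f=P_\varepsilon^{(1)}\nabla f$, averaging in time gives \eqref{eq:weak} for $(\mu^\varepsilon,b^\varepsilon)$. By \eqref{eq:dom} and H\"older's inequality,
\[
|F^\varepsilon_s|^p\le(\rho_s^\varepsilon)^{p-1}\int\eta_\varepsilon(r)\,P_\varepsilon(|b_{s-r}|^p\mu_{s-r})\,dr ,
\]
which implies \eqref{eq:cost}.

Let $W$ be a smooth time-dependent vector field with compact support in $(0,S)\times M$, and let $p'=p/(p-1)$. Integrating by parts, we get
\[
\Big|2\int\dvm W\,d\bar\mu^\varepsilon+\int\langle F^\varepsilon,W\rangle\Big|=\Big|\int\langle\hat b^\varepsilon,W\rangle\,d\bar\mu^\varepsilon\Big|\le C\,\|W\|_{L^{p'}(\bar\mu^\varepsilon)} .
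\]
As $\varepsilon\to0$, we have $P_\varepsilon^{(1)}W\to W$ uniformly, and $\bar\mu^\varepsilon\to\bar\mu$ vaguely. Thus
\[
\Big|\int\big(2\dvm W+\langle b,W\rangle\big)\,d\bar\mu\Big|\le C\,\|W\|_{L^{p'}(\bar\mu)} .
\]
By duality there is a field $\hat b$, of norm at most $C$ in $L^p(\bar\mu)$, such that
\[
2\int\dvm W\,d\bar\mu=-\int\langle b+\hat b,W\rangle\,d\bar\mu\qquad\text{for all such }W.
\]
For almost every $s$, the distributional gradient of $\mu_s$ relative to $m$ is therefore the finite measure $\frac12(b_s+\hat b_s)\mu_s$. A distribution whose gradient is a measure is a locally integrable function. So $\mu_s=\rho_sm$, and $\nabla\rho_s=\frac12(b_s+\hat b_s)\rho_s\in L^1$.
\end{proof}

\subsection{An estimate for invariant measures}

\begin{thm}\label{thm:main}
Assume {\rm(H1)} and {\rm(H2)}, and let $1<p<\infty$. Let $\mu$ be a probability measure on $M$ and $b$ a Borel vector field with $|b|\in L^p(\mu)$, such that
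\[
\int\big(\SL f+\langle b,\nabla f\rangle\big)\,d\mu=0\qquad\text{for all }f\in C_c^\infty(M).
\]
Then $\mu=\rho m$ with $\rho\in W^{1,1}_\loc(M)$, and
\begin{equation}\label{eq:main}
\Big\|\,2\frac{\nabla\rho}{\rho}-b\,\Big\|_{L^p(\mu)}\le(p^*-1)\,\|b\|_{L^p(\mu)} .
\end{equation}
In particular,
\begin{equation}\label{eq:score}
\Big\|\frac{\nabla\rho}{\rho}\Big\|_{L^p(\mu)}\le\frac{p^*}{2}\,\|b\|_{L^p(\mu)} .
\end{equation}
\end{thm}

\begin{proof}
The pair $(\mu,b)$ is a time-independent solution, and so are its smoothings. By Lemma \ref{lem:smooth} we may assume that it is regular. Apply Proposition \ref{prop:key} on $[0,S]$ and divide by $S$:
\[
\int u_\lambda(|b|,|\hat b|)\,d\mu\le\frac4S\int\varphi(\rho)\,dm+\lambda^2\int\big(1-\theta(\rho)\big)\,d\mu .
\]
The first integral on the right is finite, since $\varphi(r)\le Cr$. Letting $S\to\infty$, and then letting $\theta$ increase to $1$ on $(0,\infty)$, we obtain
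\begin{equation}\label{eq:uineq}
\int u_\lambda(|b|,|\hat b|)\,d\mu\le0\qquad\text{for all }\lambda>0 .
\end{equation}
For $p\le2$, inequality \eqref{eq:main} now follows from Lemma \ref{lem:burk}\,(i).

Let $p>2$. By the case $p=2$ we have $\int|\hat b|^2d\mu\le\int|b|^2d\mu<\infty$. The reversed solution is therefore defined, and \eqref{eq:uineq} applied to it gives $\int u_\lambda(|\hat b|,|b|)\,d\mu\le0$. The sum of these two inequalities is
\[
\int\tilde u_\lambda(|b|,|\hat b|)\,d\mu\le0 ,
\]
and Lemma \ref{lem:burk}\,(ii) yields \eqref{eq:main}. Finally, \eqref{eq:score} follows from $2\nabla\rho/\rho=b+\hat b$.
\end{proof}

\begin{remark}
For $p=1$ the theorem is false, by \cite{BPS}. For regular invariant measures, however, \eqref{eq:uineq} needs only $|b|\in L^1(\mu)$. Since $u_\lambda(x,y)+2\lambda x\ge\lambda^21_{\{y>\lambda\}}$, it gives the weak-type estimate
\[
\lambda\,\mu\big(|\hat b|>\lambda\big)\le2\,\|b\|_{L^1(\mu)} .
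\]
\end{remark}

\subsection{An estimate for evolutions}

\begin{thm}\label{thm:evol}
Assume {\rm(H1)}, {\rm(H2)} and $m(M)=1$, and let $1<p<\infty$. Let $(\mu_s,b_s)$ be a solution on $[0,S]$ with $\mu_0=m$ and $|b|\in L^p(\bar\mu)$. Then for almost every $s$ we have $\mu_s=\rho_sm$ with $\rho_s\in W^{1,1}_\loc(M)$, and
\[
\int_0^S\!\!\int\Big|2\frac{\nabla\rho_s}{\rho_s}-b_s\Big|^p\,d\mu_s\,ds\le(p^*-1)^p\int_0^S\!\!\int|b_s|^p\,d\mu_s\,ds .
\]
\end{thm}

\begin{proof}
Extend the solution to all times, with $b=0$ outside $[0,S]$, by putting $\mu_s=m$ for $s<0$ and $\mu_s=(P_{s-S}\mu_S)\,m$ for $s>S$. Its smoothings are regular solutions on $[0,\infty)$ with $\rho_0=1$. Their drift vanishes after time $S_1:=S+\varepsilon$, and $\rho_T=P_{T-S_1}\rho_{S_1}\to1$ in $L^1$ as $T\to\infty$. By Lemma \ref{lem:smooth} it suffices to prove the inequality on $[0,S_1]$ for a regular solution with these properties. Write $\bar\mu_T$ for the restriction of $\bar\mu$ to $[0,T]\times M$.

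Since $\int\varphi(\rho_0)\,dm=\varphi(1)=\varphi_*$, Proposition \ref{prop:key} gives, on letting $\theta$ increase to $1$,
\[
\int u_\lambda(|b|,|\hat b|)\,d\bar\mu_T\le0\qquad\text{for all }\lambda,T>0 .
\]
For $p\le2$ we conclude by Lemma \ref{lem:burk}\,(i).

Let $p>2$ and $T>S_1$. The case $p=2$ gives $\int(|\hat b|^2-|b|^2)\,d\bar\mu_T\le0$, and in particular the reversed solution on $[0,T]$ is defined. Apply Proposition \ref{prop:key} to it and add the two inequalities:
\[
\int\tilde u_\lambda(|b|,|\hat b|)\,d\bar\mu_T\le4\Big(\int\varphi(\rho_T)\,dm-\varphi(1)\Big)+\int\big(1-\theta(\rho)\big)|b|^2\,d\bar\mu_{S_1}.
\]
As $\tilde u_\lambda(0,y)\ge0$, we may replace $\bar\mu_T$ by $\bar\mu_{S_1}$ on the left. The first term on the right tends to zero as $T\to\infty$, because $\varphi$ is Lipschitz. The second then tends to zero as $\theta$ increases to $1$. Lemma \ref{lem:burk}\,(ii) completes the proof.
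\end{proof}

\begin{remark}
Other initial laws can be treated by concatenation. Suppose that some solution with drift $b'$ carries $m$ to $\mu_0$. Then Theorem \ref{thm:evol} holds for solutions started from $\mu_0$, with the space-time integral of $|b'|^p$ along that solution added to the integral on the right.
\end{remark}

\subsection{The best constant}

\begin{cor}\label{cor:linear}
Let $g$ be a smooth function and $A$ a smooth divergence-free vector field on a flat torus. Then for $1<p<\infty$
\[
\|\nabla g-A\|_p\le(p^*-1)\,\|\nabla g+A\|_p .
\]
In particular, $\|\partial f\|_p\le(p^*-1)\|\bar\partial f\|_p$ for all complex-valued $f\in C_c^\infty(\mathbb C)$.
\end{cor}

\begin{proof}
Normalize the volume and assume that $g$ has mean zero. For small $\delta>0$, Theorem \ref{thm:main} applies to
\[
\rho=1+\delta g,\qquad b=\frac{\delta(\nabla g+A)}{\rho},\qquad \hat b=\frac{\delta(\nabla g-A)}{\rho}.
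\]
Divide \eqref{eq:main} by $\delta$ and let $\delta\to0$.

For the second claim, regard $f=g+ih$ as a function on a large two-dimensional torus, and take $A=\nabla^\perp h:=(-\partial_2h,\partial_1h)$. Then $|\nabla g+A|=2|\bar\partial f|$ and $|\nabla g-A|=2|\partial f|$.
\end{proof}

\begin{cor}
For $d\ge2$ and $1<p<\infty$, the constant in \eqref{eq:main} is optimal on $\R^d$ with Lebesgue measure. The optimal constant in \eqref{eq:score} lies between $p^*/2-1$ and $p^*/2$.
\end{cor}

\begin{proof}
By Lehto's example \cite{Lehto}, the supremum of $\|\partial f\|_p/\|\bar\partial f\|_p$ over $f\in C_c^\infty(\mathbb C)$ is at least $p^*-1$. Given $f=g+ih$, extend $g$ and $h$ periodically and regard them as functions of the first two coordinates of $\R^d$. Let $\omega_R$ be the probability density proportional to $\exp(-R^{-1}\sqrt{1+|x|^2})$. For small $\delta$ put
\[
\rho=c\,\omega_R\,(1+\delta g),\qquad \rho b=\nabla\rho+c\,\delta\,\nabla^\perp(\omega_Rh),
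\]
where $c$ normalizes $\rho$. Then $\Delta\rho=\dv(\rho b)$, and uniformly on $\R^d$
\[
b=\delta\,\frac{\nabla g+\nabla^\perp h}{1+\delta g}+O(R^{-1}),\qquad
\hat b=\delta\,\frac{\nabla g-\nabla^\perp h}{1+\delta g}+O(R^{-1}).
\]
As $R\to\infty$, integrals of periodic functions against $\omega_R$ converge to their mean values. Letting $R\to\infty$ and then $\delta\to0$, we find that $\|\hat b\|_{L^p(\mu)}/\|b\|_{L^p(\mu)}$ tends to $\|\partial f\|_p/\|\bar\partial f\|_p$. This proves the first claim. The second follows from $2|\nabla\rho/\rho|\ge|\hat b|-|b|$.
\end{proof}

We have not determined the optimal constant in \eqref{eq:score} exactly.

\subsection{Shift inequalities}

Let $M=\R^d$ and $V=0$, and let $\mu$ and $b$ be as in Theorem \ref{thm:main}. Applying the chain rule to $(\rho+\delta)^{1/p}$ and letting $\delta\to0$, we deduce from \eqref{eq:score} that $\rho^{1/p}\in W^{1,p}(\R^d)$, with
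\[
\|\nabla\rho^{1/p}\|_p\le\frac{p^*}{2p}\,\|b\|_{L^p(\mu)} .
\]
By Minkowski's inequality, every Borel set $B$ and every $h\in\R^d$ therefore satisfy
\[
\mu(B+h)^{1/p}\le\mu(B)^{1/p}+\frac{p^*}{2p}\,|h|\,\|b\|_{L^p(\mu)} .
\]

If $|b|\le\beta$, we may sum the estimates \eqref{eq:score} over integer exponents, using $k^k\le e^kk!$. This gives
\[
\int\exp\Big(\alpha\frac{|\nabla\rho|}{\rho}\Big)\,d\mu\le\Big(1-\frac{e\alpha\beta}{2}\Big)^{-1},\qquad 0\le\alpha\beta<\frac2e .
\]
Now $\mu(\nabla_hf)=-\mu(f\langle h,\nabla\rho/\rho\rangle)$. For positive $f\in C_b^1(\R^d)$ and $\delta>e\beta|h|/2$, Young's inequality for the entropy yields
\[
|\mu(\nabla_hf)|\le\delta\big(\mu(f\log f)-\mu(f)\log\mu(f)\big)-\delta\log\Big(1-\frac{e\beta|h|}{2\delta}\Big)\,\mu(f).
\]
This is the type of derivative-entropy estimate from which shift-Harnack inequalities are obtained in \cite{Wang,TT}. Here it holds for a drift that is merely bounded and measurable, with constants independent of the dimension.

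\begin{example}
Let $\mu$ be a Borel probability measure on $\R^\infty$, and let $b:\R^\infty\to\ell^2$ be Borel with $|b|\in L^p(\mu)$, where $1<p<\infty$. Suppose that $\mu$ is infinitesimally invariant for the Ornstein--Uhlenbeck operator perturbed by $b$, that is,
\[
\sum_{i\le n}\int\big(\partial_i^2f-x_i\partial_if+b_i\partial_if\big)\,d\mu=0\qquad\text{for all }n\text{ and all }f\in C_c^\infty(\R^n).
\]
The image of $\mu$ on $\R^n$ satisfies the assumptions of Theorem \ref{thm:main}, with $m$ the standard Gaussian measure. Its drift is the conditional expectation of $(b_1,\dots,b_n)$ given $(x_1,\dots,x_n)$. The logarithmic gradients $v^n$ of the corresponding densities are therefore bounded in $L^p(\mu;\ell^2)$ by $\frac{p^*}2\|b\|_{L^p(\mu)}$.

For $i\le n\le N$ and $f\in C_c^\infty(\R^n)$, a cut-off in the remaining variables shows that $\int(\partial_if-x_if)\,d\mu=-\int fv_i^N\,d\mu$. Any weak limit point $v$ of the sequence $(v^N)$ thus satisfies
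\[
\int(\partial_if-x_if)\,d\mu=-\int f\,v_i\,d\mu,\qquad \|v\|_{L^p(\mu;\ell^2)}\le\frac{p^*}{2}\,\|b\|_{L^p(\mu;\ell^2)} .
\]
So $\mu$ has a logarithmic gradient relative to Gaussian measure, and this gradient is $p$-integrable whenever the perturbation $b$ is.
\end{example}

\end{document}
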